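# Isospectral potentials and conformally equivalent isospectral metrics on spheres of every dimension $n\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct nonisometric isospectral metrics $\varphi_1g$ and $\varphi_2g$ on the sphere $S^n$ and on the ball $B^{n+1}$. The functions $\varphi_1,\varphi_2$ are also noncongruent isospectral potentials for $\hbar^2\Delta_g+\varphi$, with an intertwining operator independent of $\hbar$. We prove that no such potentials exist on any Riemannian two-sphere, so for them the range $n\ge3$ is optimal. The construction also applies to every compact simple Lie group of rank at least two, with $g$ left-invariant. We know of no earlier nonisometric isospectral metrics on $S^3$ or $S^4$, conformally equivalent or not.

## Introduction

Let $(M,g)$ be a compact connected Riemannian manifold with Laplacian $\Delta_g\ge0$. We are concerned with two questions.

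- Can nonisometric metrics $\varphi_1g$ and $\varphi_2g$ have the same spectrum?
- Can $\hbar^2\Delta_g+\varphi_1$ and $\hbar^2\Delta_g+\varphi_2$ have the same spectrum for all $\hbar\neq0$, although no isometry of $g$ carries $\varphi_1$ to $\varphi_2$?

Gordon and Schueth [GS] gave the first affirmative answers on simply connected closed manifolds. Their examples live on $S^n$ and $B^{n+1}$ for certain $n\ge7$, and on some orthogonal, spin and special unitary groups of rank at least seven.

Call two potentials *uniformly isospectral* if some unitary operator commutes with $\Delta_g$ and conjugates the first to the second. This implies isospectrality for every $\hbar$, and it is what the construction in [GS] provides. Our results are as follows. On balls, all spectral statements hold for both Dirichlet and Neumann conditions.

**(A)** *Let $n\ge3$, and let $M$ be $S^n$ or $B^{n+1}$. There are a smooth metric $g$ and positive smooth functions $\varphi_1,\varphi_2$ on $M$ such that*

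1. *$\varphi_1g$ and $\varphi_2g$ are isospectral and not isometric;*
2. *$\varphi_1$ and $\varphi_2$ are noncongruent, uniformly isospectral potentials on $(M,g)$.*

*The $\varphi_i$ can be taken arbitrarily $C^\infty$-close to $1$. The metric $g$ can be taken arbitrarily close to the standard one, in the $C^\infty$ topology if $n\ge4$ and in the $C^0$ topology if $n=3$.*

**(B)** *Conclusions 1 and 2 hold on every compact connected simple Lie group other than $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$, with $g$ left-invariant and arbitrarily close to a bi-invariant metric.*

**(C)** *For every smooth metric on $S^2$, uniformly isospectral smooth potentials are congruent. Hence, for $n\ge2$, noncongruent uniformly isospectral potentials exist for some metric on $S^n$ if and only if $n\ge3$.*

For a single value of $\hbar$ the situation is different: we give noncongruent isospectral potentials on $S^2$, $B^2$ and $B^3$. We do not decide whether these three manifolds carry nonisometric isospectral metrics. Nor do we decide whether $g$ in (A) can be the standard metric, or $C^\infty$-close to it when $n=3$.

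We recall the closest earlier work. Brooks [Br] obtained isospectral potentials, and Brooks, Perry and Yang [BPY] obtained conformally equivalent isospectral metrics, from Sunada's covering method [Su]. The method of torus actions, due to Gordon, led to Schueth's simply connected examples [Sch1] and to her conformally equivalent examples on products of Lie groups with tori [Sch2]. Isospectral metrics on spheres were found by Gordon [Go] for $n\ge8$ and by Szabó [Sz]. Schueth [Sch3] reached $S^5$ and $B^6$, which appear to have remained the lowest dimensions known, even without the requirement of conformal equivalence. Proctor [Pr] extended the results of [GS] to $\mathrm{Sp}(n)$, $n\ge6$.

From the torus method we take the decomposition of functions into weight spaces. From [GS] we take the passage from two metrics to two conformal factors, by means of an isometry that moves the factor. The new ingredient is the reason for isospectrality. Our metrics are not invariant under the group that defines the weight spaces, and their Laplacians are block *tridiagonal*. We then use the elementary fact that a diagonal unitary matrix can change the phases of the off-diagonal entries of a Jacobi matrix at will.

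Sections 1 and 2 contain the criteria for isospectrality and nonisometry. The examples are constructed in Sections 3 and 4 and shown to be nontrivial in Section 5. The three-sphere needs only Sections 1 and 2 and items 4.1, 4.2 and 5.2. Section 6 treats dimension two.

## §1 Isospectrality by conjugation of phases

**1.1 Notation.** Let a compact Lie group $\mathcal G$ act smoothly, and not transitively, on a compact connected manifold $M$. "Invariant" and "orbit" refer to this action, which need not be isometric.

We fix a closed subgroup of $\mathcal G$ and write $\mathcal D_\mu$ for its isotypic components in $C^\infty(M,\mathbb C)$. They will be indexed by the elements $\mu$ of a lattice, and some may be zero. For an invariant volume form they are pairwise orthogonal. They are stable under multiplication by invariant functions. By the Peter–Weyl theorem, the algebraic sum $\mathcal D=\bigoplus\mathcal D_\mu$ is dense in $H^1(M)$, and its elements with support in the interior are dense in $H^1_0(M)$.

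The dual of a metric $g$ is denoted by $g^*$. Products of vector fields are symmetric products:
$$(XY)(\xi,\xi')=\tfrac12\bigl(\xi(X)\xi'(Y)+\xi(Y)\xi'(X)\bigr).$$
All tensors are extended complex linearly.

**1.2 Definition.** Let $\eta\ne0$ be a lattice vector, and let $p_\mu$ be complex numbers. Two Hermitian forms $E^+,E^-$ on $\mathcal D$ are *phase conjugate*, with step $\eta$ and coefficients $p_\mu$, if

- (a) both vanish on $\mathcal D_\mu\times\mathcal D_\nu$ unless $\nu-\mu\in\{0,\eta,-\eta\}$;
- (b) they agree on each $\mathcal D_\mu\times\mathcal D_\mu$;
- (c) on each $\mathcal D_\mu\times\mathcal D_{\mu+\eta}$ we have $E^+=p_\mu C_\mu$ and $E^-=\overline{p_\mu}\,C_\mu$ for some sesquilinear form $C_\mu$.

Two metrics $g^+,g^-$ are *phase conjugate* if they have the same invariant volume form $d\mathrm{vol}$ and, for every real invariant smooth function $\psi$, the forms
$$E^\pm_\psi(u,v)=\int_M\psi\,(g^\pm)^*(du,d\bar v)\,d\mathrm{vol}$$
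are phase conjugate, with step and coefficients independent of $\psi$.

**1.3 Lemma.** *Let $E^\pm$ be phase conjugate. There is an operator $U$, depending only on the step and the coefficients, that acts on each $\mathcal D_\mu$ by a scalar of modulus one and satisfies $E^-(Uu,Uv)=E^+(u,v)$.*

*Proof.* On each coset of $\mathbb Z\eta$, choose recursively numbers $\zeta_\mu$ of modulus one with
$$\zeta_\mu\,\overline{\zeta_{\mu+\eta}}\;\overline{p_\mu}=p_\mu .$$
Let $U=\zeta_\mu$ on $\mathcal D_\mu$. The identity holds on $\mathcal D_\mu\times\mathcal D_{\mu+\eta}$ by (c), on $\mathcal D_{\mu+\eta}\times\mathcal D_\mu$ by Hermitian symmetry, and on all other pairs by (a) and (b). ∎

**1.4 Theorem.** *Let $g^\pm$ be phase conjugate metrics, and let $\varphi$ be a positive invariant smooth function.*

*(i) The metrics $\varphi g^+$ and $\varphi g^-$ are isospectral.*

*(ii) Suppose that $\tau^*g^-=g^+$ for a diffeomorphism $\tau$. Then $\varphi g^+$ and $(\tau^*\varphi)g^+$ are isospectral, and $\varphi$ and $\tau^*\varphi$ are uniformly isospectral potentials on $(M,g^+)$.*

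*If $M$ has boundary, this holds for both Dirichlet and Neumann conditions.*

*Proof.* The operator $U$ of Lemma 1.3 carries $E^+_\psi$ to $E_\psi^-$ and preserves $\int\psi|u|^2d\mathrm{vol}$, for all invariant $\psi$ simultaneously. Taking $\psi=1$, we see that it extends to a unitary operator on $L^2$ which restricts to automorphisms of $H^1$ and $H_0^1$. If $m=\dim M$, the Rayleigh quotient of $\varphi g^\pm$ is
$$E^\pm_{\varphi^{m/2-1}}(u,u)\Big/\int_M\varphi^{m/2}|u|^2\,d\mathrm{vol}.$$
So (i) follows from the min-max principle.

The first claim in (ii) follows from (i), since $\tau^*(\varphi g^-)=(\tau^*\varphi)g^+$. Moreover, $U\Delta_{g^+}=\Delta_{g^-}U$ and $U\varphi=\varphi U$. Hence the unitary operator $\tau^*U$ commutes with $\Delta_{g^+}$ and conjugates $\varphi$ to $\tau^*\varphi$. ∎

The use of $\tau$ in (ii) follows [GS, 1.5 and 1.6].

## §2 Nonisometry for generic conformal factors

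We say that a diffeomorphism *fixes the orbits* if it maps each orbit to itself. "Generic" refers to a residual, hence dense, subset of the Fréchet space of real invariant smooth functions.

**2.1 Lemma.** *Let $S$ be a second countable finite-dimensional manifold. Let $(F_s)_{s\in S}$ and $(\kappa_s)_{s\in S}$ be smooth families of diffeomorphisms and of real functions on the interior of $M$. For generic $u$, the equation*
$$u-u\circ F_s=\kappa_s \tag{1}$$
*can hold only if $F_s$ fixes the orbits.*

*Proof.* Suppose that $p$ and $F_{s_0}(p)$ lie in different orbits. Choose disjoint invariant open neighborhoods $V$ and $V'$ of these points. The orbits have positive codimension, so there are points $p_1,\dots,p_N\in V$ near $p$, in distinct orbits, with $N>\dim S$. We may assume that $F_s(p_i)\in V'$ for all $s$ in a compact neighborhood $C$ of $s_0$. Choose invariant functions $f_j$ supported in $V$ with $f_j(p_i)=\delta_{ij}$.

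The set $\mathcal B_C$ of those $u$ that satisfy (1) for some $s\in C$ is closed. For any fixed $u$, the condition $u+\sum t_jf_j\in\mathcal B_C$ forces
$$t_i=\kappa_s(p_i)+u(F_s(p_i))-u(p_i),\qquad i=1,\dots,N,$$
for some $s\in C$. Such vectors $t$ form a null set in $\mathbb R^N$, because $N>\dim S$. So $\mathcal B_C$ is nowhere dense. Countably many such sets $C$ cover all $s$ for which $F_s$ does not fix the orbits. ∎

**2.2 Proposition.** *Let $\dim M\ge3$, and let $g^\pm$ be metrics that satisfy*

> (N) *no isometry $(M,g^+)\to(M,g^-)$ fixes the orbits.*

*Then $e^ug^+$ and $e^ug^-$ are not isometric for generic $u$.*

*Proof.* The conformal transformations of a connected Riemannian manifold of dimension at least three form a second countable Lie group acting smoothly [Ko, IV.6]. So the conformal diffeomorphisms $F$ from $g^+$ to $g^-$ on the interior of $M$, if there are any, form a family as in Lemma 2.1. Define $\kappa_F$ by $F^*g^-=e^{\kappa_F}g^+$.

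An isometry $F$ from $e^ug^+$ to $e^ug^-$ belongs to this family and satisfies (1). For generic $u$ it therefore fixes the orbits. Then $u\circ F=u$, so $\kappa_F=0$, contrary to (N). ∎

**2.3 Corollary.** *Let $\dim M\ge3$. Let $g^\pm$ be phase conjugate metrics that satisfy* (N), *and suppose that $\tau^*g^-=g^+$. For generic $u$, conclusions 1 and 2 of* (A) *hold with $g=g^+$, $\varphi_1=e^u$ and $\varphi_2=\tau^*\varphi_1$.*

*Proof.* Combine 1.4 and 2.2. As noted in [GS, 2.3], a congruence between the potentials would be an isometry between $\varphi_1g$ and $\varphi_2g$. ∎

To prove (A) and (B), it remains to construct $g^\pm$ and $\tau$ and to verify (N).

## §3 Examples I: Simple Lie groups of rank at least two

**3.1 Notation.** Let $G$ be a compact connected simple Lie group of rank at least two, with a bi-invariant metric $g_0$. We regard $\mathfrak g$ as the space of left-invariant vector fields. Fix a maximal torus $T$ with Lie algebra $\mathfrak t$, a root $\eta\in\mathfrak t^*$, and a nonzero $Y\in\ker\eta$.

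Let $\mathfrak s\cong\mathfrak{su}(2)$ be the subalgebra belonging to $\eta$. It has an orthonormal basis $H,X_1,X_2$ such that $H\in\mathfrak t$ and $W=X_1+iX_2$ satisfies $[V,W]=i\eta(V)W$ for $V\in\mathfrak t$.

Let $\tau$ be a Chevalley involution of $G$, that is, an involutive automorphism that acts on $T$ by inversion. It acts on $\mathfrak s$ as a rotation reversing $H$. After rotating the pair $X_1,X_2$, we may therefore assume
$$\tau_*H=-H,\quad \tau_*Y=-Y,\quad \tau_*X_1=-X_1,\quad \tau_*X_2=X_2 .$$

Let $\mathcal G$ be the centralizer of $\ker\eta$ in $G$. It is a proper closed connected subgroup, with Lie algebra $\mathfrak s\oplus\ker\eta$. We let it act by right translations. We use the weight spaces of $T\subset\mathcal G$:
$$\mathcal D_\mu=\{u: Vu=i\mu(V)u\text{ for all }V\in\mathfrak t\}.$$

**3.2 Example.** For small $\varepsilon>0$, define left-invariant metrics by
$$(g^\pm)^*=g_0^*+\varepsilon Q^\pm,\qquad Q^\pm=HX_1+Y(H\pm X_2).$$
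Then $\tau^*g^-=g^+$. In particular, both volume forms are the same multiple of Haar measure.

Put $Z^\pm=H\mp iY$, so that $Q^\pm=HY+\operatorname{Re}(Z^\pm W)$. The tensor $g_0^*+\varepsilon HY$ is $T$-invariant, and $W$ raises weights by $\eta$. This gives 1.2(a) and (b).

If $\psi$ is invariant, then $W\psi=0$. For $u\in\mathcal D_\mu$ and $v\in\mathcal D_{\mu+\eta}$, integration by parts gives
$$E^\pm_\psi(u,v)=\frac\varepsilon4\int\psi\,(Z^\pm u\cdot W\bar v+Wu\cdot Z^\pm\bar v)
=-\frac{i\varepsilon}4\,(2\mu+\eta)(Z^\pm)\int\psi\,(Wu)\,\bar v .$$
So $g^\pm$ are phase conjugate, with $p_\mu=(2\mu+\eta)(Z^+)$.

## §4 Examples II: Spheres and balls

**4.1 Notation.** On $\mathbb C^2$ write $z_j=r_je^{i\theta_j}$ and $\partial_j=\partial/\partial\theta_j$. Put
$$K=\partial_1+\partial_2,\qquad L=\partial_1-\partial_2 .$$
In both examples below, the union of the principal orbits is a product $\Omega\times N$, where $\Omega$ is connected and the orbits are the sets $\{y\}\times N$. The standard metric $g_0$ is the sum of a metric $g_\Omega$ and a family of metrics on $N$. We alter only this family, and only over a compact subset of $\Omega$. The resulting metrics are therefore smooth on $M$.

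**4.2 Example: $S^3$ and $B^4$.** Let $M$ be the unit sphere or ball in $\mathbb C^2$, and let $\mathcal G=N=T^2$ rotate the two coordinates. Then $\Omega$ consists of the pairs $y=(r_1,r_2)$ of positive numbers with $r_1^2+r_2^2=1$, respectively $\le1$, and
$$g_0^*=g_\Omega^*+r_1^{-2}\partial_1^2+r_2^{-2}\partial_2^2 .$$

We first make the orbits square near an interior point $y_0\in\Omega$ with $r_1=r_2$. Let $\chi:\Omega\to[0,1]$ be smooth, symmetric in $r_1,r_2$, supported in a small neighborhood of $y_0$, and equal to $1$ near $y_0$. Put
$$a_j=(1-\chi)\,r_j^{-2}+\frac{2\chi}{r_1^2+r_2^2}.$$
Next choose a smooth function $c:\Omega\to\mathbb C$, symmetric in $r_1,r_2$ and supported in $\{\chi=1\}$, such that $|c|<1$ and
$$\text{the values of $c$ do not all lie on one real line through $0$.} \tag{2}$$
With $\theta=\theta_1+\theta_2$, define
$$(g^\pm)^*=g_\Omega^*+a_1\partial_1^2+a_2\partial_2^2+\operatorname{Re}\bigl(c\,e^{i\theta}(K\pm iL)^2\bigr). \tag{3}$$

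On the support of $c$ we have $a_1=a_2=:a\ge2$. There the orbit part of (3) has, in the frame $K,L$, the matrix
$$\begin{pmatrix}\frac a2+\operatorname{Re}(ce^{i\theta})&\mp\operatorname{Im}(ce^{i\theta})\\[2pt] \mp\operatorname{Im}(ce^{i\theta})&\frac a2-\operatorname{Re}(ce^{i\theta})\end{pmatrix}.$$
It is positive definite, with determinant $a^2/4-|c|^2$. So $g^\pm$ are Riemannian metrics with the same invariant volume form.

Let $\mathcal D_\mu$, for $\mu\in\mathbb Z^2$, be the space of smooth functions of the form $f(y)e^{i(\mu_1\theta_1+\mu_2\theta_2)}$. Take $\eta=(1,1)$. The last term of (3) couples only weights that differ by $\pm\eta$, and the other terms are invariant. So 1.2(a) and (b) hold.

Put $k=\mu_1+\mu_2$ and $l=\mu_1-\mu_2$. For $u\in\mathcal D_\mu$ and $v\in\mathcal D_{\mu+\eta}$ we have
$$(K\pm iL)u=i(k\pm il)u,\qquad (K\pm iL)\bar v=-i(k+2\pm il)\bar v .$$
Hence
$$E^\pm_\psi(u,v)=\tfrac12(k\pm il)(k+2\pm il)\int_M\psi\,c\,e^{i\theta}u\bar v\,d\mathrm{vol},$$
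and $g^\pm$ are phase conjugate.

The map $\tau(z_1,z_2)=(z_2,z_1)$ preserves $K$, $\theta$, $c$ and the invariant part of (3), and it reverses $L$. So $\tau^*g^-=g^+$. Finally, $g^\pm$ tend uniformly to $g_0$ as the support of $\chi$ shrinks to $y_0$ and $\sup|c|\to0$.

Making the orbits square is not a $C^1$-small change. For $n\ge4$ we avoid this step by using three-spheres as orbits. This requires two lemmas.

**4.3 Notation.** Let $h_0$ be the unit round metric on $S^3$. The function $x=|z_1|^2-|z_2|^2$ satisfies $\Delta x=8x$ and $Kx=0$. Let $\mathcal H_{l,k}$ be the space of spherical harmonics $u$ of degree $l$ with $Ku=iku$. The nonzero spaces $\mathcal H_{l,k}$ are the isotypic components of $\mathrm U(2)$. Put
$$P^\pm=x\,(h_0^*-3K^2)\pm\sqrt3\,(\nabla x)K .$$

**4.4 Lemma.** *Let $u\in\mathcal H_{l,k}$ and $v\in\mathcal H_{l',k'}$. The integral $\int_{S^3}P^\pm(du,d\bar v)$ vanishes unless $k'=k$ and $l'-l\in\{0,\pm2\}$. For $l'=l$ it does not depend on the sign. For $l'=l+2$ it equals*
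$$(l\pm i\sqrt3k)(l+4\pm i\sqrt3k)\int_{S^3}x\,u\bar v .$$

*Proof.* Since $P^\pm$ and $x$ are invariant under the flow of $K$, we may assume $k'=k$. For eigenfunctions $f_i$ with eigenvalues $\lambda_i$, Green's formula gives
$$\int f_1\,h_0^*(df_2,df_3)=\tfrac12(\lambda_2+\lambda_3-\lambda_1)\int f_1f_2f_3 .$$
We also have
$$\bigl((\nabla x)K\bigr)(du,d\bar v)=\tfrac{ik}2\bigl(u\,h_0^*(dx,d\bar v)-\bar v\,h_0^*(dx,du)\bigr).$$
With $\lambda=l(l+2)$ and $\lambda'=l'(l'+2)$, it follows that
$$\int P^\pm(du,d\bar v)=\Bigl(\frac{\lambda+\lambda'-8}2-3k^2\pm\frac{i\sqrt3\,k}2(\lambda'-\lambda)\Bigr)\int x\,u\bar v .$$
Since $x$ is a homogeneous quadratic polynomial, the last integral vanishes unless $l'-l\in\{0,\pm2\}$. For $l'=l$ the term with the sign vanishes. For $l'=l+2$ the bracket is $l(l+4)-3k^2\pm i\sqrt3k(2l+4)$, which factors as stated. ∎

**4.5 Lemma.** *There are real analytic functions $\alpha,\beta,\gamma$ of $b^2$, defined for small $|b|$ and with $\gamma(0)=0$, such that the tensors*
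$$A_b^\pm=h_0^*+bP^\pm+b^2\alpha L^2+2b\beta\,LK+\gamma K^2$$
*have, relative to $h_0^*$, the same determinant, and this determinant is constant on $S^3$.*

*Proof.* Use the coordinates $x,\theta_1,\theta_2$. Put $X=2\,\partial/\partial x$, $s=1-x^2$ and $w=1+bx$. Then
$$h_0^*=sX^2+s^{-1}(L^2-2xLK+K^2),\qquad \nabla x=2sX .$$
In the frame $X,L,K$, the tensor $h_0^*$ has determinant $1$, and $A_b^\pm$ has the matrix
$$\begin{pmatrix} ws&0&\pm\sqrt3\,bs\\ 0&w/s+b^2\alpha&-wx/s+b\beta\\ \pm\sqrt3\,bs&-wx/s+b\beta&w/s+\gamma-3bx\end{pmatrix}.$$
With $\delta=\alpha\gamma-\beta^2$, its determinant is, for either sign,
$$w^3+w^2(b^2\alpha+\gamma+2b\beta x)+b^2\delta\,ws-3b(x+b)(w+b^2\alpha s).$$
This is a cubic polynomial in $x$. For $j=1,2,3$, the coefficient of $x^j$ is $b^jD_j$, where
$$\begin{aligned}D_1&=2\beta+2\gamma+b^2(\delta-\alpha-3),\\ D_2&=4\beta+\gamma-\delta+4b^2\alpha,\\ D_3&=1+3\alpha+2\beta-\delta .\end{aligned}$$
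All three vanish at $b=0$, $(\alpha,\beta,\gamma)=(-\frac13,0,0)$. At that point the Jacobian matrix with respect to $(\alpha,\beta,\gamma)$ has rows $(0,2,2)$, $(0,4,\frac43)$ and $(3,2,\frac13)$, and determinant $-16$. The implicit function theorem completes the proof. ∎

In particular, $A_b^\pm=h_0^*+bP^\pm+O(b^2)$.

**4.6 Example: $S^n$ and $B^{n+1}$ for $n\ge4$.** Let $M$ be the unit sphere or ball in $\mathbb C^2\oplus\mathbb R^{n-3}$. Let $\mathcal G=\mathrm U(2)$ act on the first summand, so that $N=S^3$. Then $\Omega$ consists of the points $y=(\rho,t)\in(0,\infty)\times\mathbb R^{n-3}$ with $\rho^2+|t|^2=1$, respectively $\le1$, and $g_0=g_\Omega+\rho^2h_0$. Write $y'=(\rho,-t)$.

We identify $\mathfrak{su}(2)$ with a space of linear vector fields on $S^3$. Their inner products are constant, and $L$ corresponds to $\operatorname{diag}(i,-i)$. Let
$$Y=\begin{pmatrix}i&1+i\\-1+i&-i\end{pmatrix},$$
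and let $Y'$ be the complex conjugate matrix. Then $L,Y,Y'$ is a basis of $\mathfrak{su}(2)$, and $\langle Y,L\rangle=1=-\langle Y',L\rangle$.

Choose small, nonnegative, nonzero smooth functions $a,b$ with compact support in the interior of $\Omega$. We require that $b(y')=b(y)$, and that $b(y)$, $a(y)$ and $a(y')$ have pairwise disjoint supports. Define
$$(g^\pm)^*=g_\Omega^*+\rho^{-2}\bigl(A^\pm_{b(y)}+a(y)\,Y^2+a(y')\,Y'^2\bigr).$$
By Lemma 4.5, and because $Y$ and $Y'$ have constant length, these metrics have the same invariant volume form.

Let $\mathcal D_{(l,k)}$ consist of the smooth functions whose restriction to each $\{y\}\times S^3$ lies in $\mathcal H_{l,k}$. Differentiation along $\Omega$, $K$, $L$, $Y$ or $Y'$ preserves this condition. Hence all terms other than $bP^\pm$ contribute only to the diagonal blocks, and they do so independently of the sign. Integrating Lemma 4.4 over $\Omega$, we find that $g^\pm$ are phase conjugate, with
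$$\eta=(2,0),\qquad p_{(l,k)}=(l+i\sqrt3k)(l+4+i\sqrt3k).$$

Complex conjugation on $\mathbb C^2$ preserves $x$, reverses $K$ and $L$, and exchanges $Y$ and $Y'$. So $\tau(z,t)=(\bar z,-t)$ satisfies $\tau^*g^-=g^+$. Scaling $a$ and $b$ down, we obtain $g^\pm\to g_0$ in $C^\infty$.

## §5 Nontriviality of the examples

We verify (N) in each case. By Corollary 2.3, this completes the proofs of (A) and (B). Throughout, we suppose that $F:(M,g^+)\to(M,g^-)$ is an isometry that fixes the orbits, and we derive a contradiction.

In the examples of Section 4, $F$ preserves the orthogonal complements of the orbits, which are the tangent spaces of the slices $\Omega\times\{q\}$. Since $\Omega$ is connected,
$$F(y,q)=(y,f(q))$$
for one diffeomorphism $f$ of $N$. For every $y$, this same $f$ carries the orbit metric of $g^+$ to that of $g^-$.

**5.1 Proof of (N) for Example 3.2.** Let $\mathfrak m$ be the orthogonal complement of $\mathfrak s\oplus\ker\eta$. It is the same for $g_0$, $g^+$ and $g^-$, and it defines a principal connection on $G\to G/\mathcal G$. Since $\mathfrak m$ is $\operatorname{Ad}_{\mathcal G}$-invariant, the subalgebra it generates is a nonzero ideal, hence all of $\mathfrak g$. So every point of $G$ is joined to the identity $e$ by a piecewise smooth horizontal curve.

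Put $k=F(e)\in\mathcal G$, and let $R_k$ be the right translation. The map $R_k^{-1}\circ F$ fixes $e$, covers the identity of $G/\mathcal G$, and preserves the connection. By uniqueness of horizontal lifts it is the identity. Thus $F=R_k$, and $\operatorname{Ad}_k^{-1}Q^+=Q^-$.

Now $\operatorname{Ad}_k^{-1}$ fixes $Y$ and acts on $\mathfrak s$ by a rotation. This rotation must preserve the tensor $HX_1$ and send $H+X_2$ to $H-X_2$. The tensor $HX_1$ has simple eigenvalues on $\mathfrak s$, with eigenvectors $H+X_1$, $H-X_1$ and $X_2$. So the rotation is diagonal in this basis, and its signs must be $+,+,-$. This is impossible for a rotation. ∎

**5.2 Proof of (N) for Example 4.2.** On the set where $c=0$, the ratio $a_1/a_2$ is not constant. Hence $f_*$ preserves both $\partial_1^2$ and $\partial_2^2$, and
$$f(\theta_1,\theta_2)=(\epsilon_1\theta_1+s_1,\ \epsilon_2\theta_2+s_2),\qquad \epsilon_j=\pm1 .$$
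Moreover, $f$ pulls back $\operatorname{Re}(ce^{i\theta}(K-iL)^2)$ to $\operatorname{Re}(ce^{i\theta}(K+iL)^2)$. Comparing Fourier modes gives $\epsilon_1=\epsilon_2$. Put $s=s_1+s_2$, and compare the coefficients of $e^{i\theta}$.

If $\epsilon_1=1$, then $ce^{is}(K-iL)^2=c\,(K+iL)^2$. This forces $c\equiv0$.

If $\epsilon_1=-1$, then $\bar c\,e^{-is}=c$ on all of $\Omega$. So $c$ takes its values in $e^{-is/2}\mathbb R$.

Both cases contradict (2). ∎

**5.3 Proof of (N) for Example 4.6.** Taking $y$ outside all three supports, we see that $f\in\mathrm O(4)$. The function $b$ takes all values in some interval $[0,b_0]$, so $f_*A_b^+=A_b^-$ on this interval. Differentiating at $b=0$ gives $f_*P^+=P^-$.

Relative to $h_0^*$, the determinant of $P^\pm$ is $x^3-3x$, as one computes in the frame used in 4.5. This polynomial is injective on $[-1,1]$. So $f$ preserves $x$ and lies in $\mathrm O(2)\times\mathrm O(2)$. From
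$$P^\pm(dx,\cdot)=x\nabla x\pm\tfrac{\sqrt3}2|\nabla x|^2K$$
we get $f_*K=-K$. Thus $f_*$ reverses both $\partial_1$ and $\partial_2$, and $f_*L=-L$.

Over the supports of $a(y)$ and $a(y')$ we find $f_*Y=\pm Y$ and $f_*Y'=\pm Y'$. Both signs are negative, since $\langle Y,L\rangle$ and $\langle Y',L\rangle$ are nonzero constants. So $f_*=-\mathrm{Id}$ on $\mathfrak{su}(2)$. This is impossible, because $f_*$ preserves brackets. ∎

**5.4 Remarks.** (i) *Every compact connected manifold of dimension at least three with an effective smooth $T^2$-action carries nonisometric isospectral metrics.* Indeed, choose a small tube $\Omega\times T^2$ around a free interior orbit. Choose an invariant metric whose dual on the tube is $g_\Omega^*+a_1\partial_1^2+a_2\partial_2^2$, with $a_1/a_2$ nonconstant and $a_1=a_2=2$ on some open set. Add the last term of (3), with $c$ supported in that set and satisfying (2). Then 4.2, 5.2, 1.4(i) and 2.2 apply without change.

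(ii) The metrics $\varphi g^\pm$ of Example 4.2 are locally isometric. Off the support of $c$ they coincide, and where $\chi=1$ they are exchanged by $(y,\theta_1,\theta_2)\mapsto(y,\theta_2,\theta_1)$.

## §6 Dimension two

For a single value of $\hbar$ we can drop the condition on the volume form, because its effect can be absorbed into the potential. By scaling the potentials, it suffices to treat $\hbar=1$.

**6.1 Proposition.** *On each of $S^2$, $B^2$ and $B^3$ there are metrics $g$, arbitrarily $C^\infty$-close to the standard one, with noncongruent real smooth potentials $V^\pm$ such that $\Delta_g+V^+$ and $\Delta_g+V^-$ are isospectral.*

*Proof.* Let $\mathcal G=S^1$ rotate the first two coordinates, with angle $\theta$ and weight spaces $\mathcal D_k$. Let $c$ be a small invariant function that satisfies (2) and vanishes near the fixed points and near the boundary. Put $w=\operatorname{Re}(ce^{i\theta})$ and $g^*=g_0^*+w\,\partial_\theta^2$. For real invariant $\varphi$, consider
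$$E^\pm(u,v)=\int_M\bigl(g^*(du,d\bar v)+(\varphi\pm\partial_\theta w)\,u\bar v\bigr)\,d\mathrm{vol}_{g_0}.$$
These forms satisfy 1.2(a) and (b) with step $1$. On $\mathcal D_k\times\mathcal D_{k+1}$ they equal
$$\tfrac12\bigl(k(k+1)\pm i\bigr)\int_M ce^{i\theta}u\bar v\,d\mathrm{vol}_{g_0}.$$
By Lemma 1.3 they define unitarily equivalent operators on $L^2(M,g_0)$.

Write $d\mathrm{vol}_{g_0}=q^2d\mathrm{vol}_g$ with $q>0$, and note that $q=1$ near the boundary. The unitary map $u\mapsto qu$ turns these operators into $\Delta_g+V^\pm$, where
$$V^\pm=\varphi-q^{-1}\Delta_gq\pm\partial_\theta w .$$
The equation $V^-\circ F=V^+$, with $F$ in the isometry group of $g$, has the form (1) for $\varphi$. So for generic $\varphi$, any solution $F$ fixes the orbits. As in Section 5, $F$ then acts by $\theta\mapsto\pm\theta+s$ and preserves $w$. By (2) it is the identity. But $V^+\ne V^-$. ∎

The next theorem implies (C), since the case of constant potentials is trivial.

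**6.2 Theorem.** *Let $M$ and $M'$ be smooth Riemannian two-spheres with Laplacians $\Delta$ and $\Delta'$. Let $\varphi$ and $\varphi'$ be real smooth functions on them, with $\varphi$ nonconstant. Suppose that a unitary operator $U:L^2(M)\to L^2(M')$ satisfies*
$$U\Delta U^{-1}=\Delta',\qquad U\varphi U^{-1}=\varphi'.$$
*Then there is an isometry $F:M\to M'$ with $\varphi'\circ F=\varphi$.*

**6.3 Known results used in the proof.**

**(T)** Let $V$ be a nonempty open subset of a closed connected Riemannian manifold, let $r>0$, and let $u\in L^2$. Then $\cos(s\sqrt\Delta)u$ vanishes on $V$ for all $|s|<r$ if and only if $u$ vanishes on $V_r=\{d(\cdot,V)<r\}$. This is finite propagation speed together with Tataru's unique continuation theorem [Ta]; see [LL] for the global form.

**(S)** A *submetry* is a map that sends each metric ball onto the ball of the same radius about the image of its center. Let $\pi:M\to X$ be a submetry from a closed connected Riemannian surface. Then $X$ is an Alexandrov space of dimension at most two [BGP]. So $X$ is a point, an interval, a circle, or two-dimensional. In the last case $\pi$ is a covering of Riemannian orbifolds [La, Theorem 1.2], and it is the universal covering if $M$ is simply connected (Thurston; see [La, §2.2]).

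**(H)** If a differential operator with real principal symbol $\sigma$ annihilates a distribution, then the wave front set of that distribution lies in $\{\sigma=0\}$ and is invariant under the Hamiltonian flow of $\sigma$ [Hö, Theorem 26.1.1].

The use of (T) to recover distance functions comes from Belishev's boundary control method [Be]. For the microlocal study of intertwining operators, compare Zelditch [Ze].

**6.4 Proof of Theorem 6.2.**

*Step 1: A common quotient.* Consider the continuous functions $f$ on $M$ for which $UfU^{-1}$ is multiplication by a continuous function on $M'$. They form a unital commutative $C^*$-algebra $C(X)$. Gelfand duality gives continuous surjections $\pi:M\to X$ and $\pi':M'\to X$ with
$$U(f\circ\pi)U^{-1}=f\circ\pi'\qquad\text{for all } f\in C(X).$$
We have $\varphi=\hat\varphi\circ\pi$ and $\varphi'=\hat\varphi\circ\pi'$ for some $\hat\varphi\in C(X)$. It suffices to find an isometry $F$ with $\pi'\circ F=\pi$.

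Let $O\subset X$ be open and nonempty, and put $V=\pi^{-1}(O)$ and $V'=\pi'^{-1}(O)$. Then $U$ maps $L^2(V)$ onto $L^2(V')$. It also intertwines the operators $\cos(s\sqrt\Delta)$ and $\cos(s\sqrt{\Delta'})$. By (T), it maps $L^2(V_r)$ onto $L^2(V'_r)$ for every $r$. Hence it conjugates $d(\cdot,V)$ to $d(\cdot,V')$.

Let $O$ shrink to a point $x$. The distance functions converge uniformly, so there is a function $\delta(\cdot,x)\in C(X)$ with
$$d(p,\pi^{-1}(x))=\delta(\pi(p),x),\qquad d(p',\pi'^{-1}(x))=\delta(\pi'(p'),x).$$
Thus the fibers are equidistant, $\delta$ is a metric on $X$, and both $\pi$ and $\pi'$ are submetries onto $(X,\delta)$.

The space $X$ is not a point, since $\varphi$ is nonconstant. If $\dim X=2$, then by (S) both $\pi$ and $\pi'$ are universal orbifold coverings, and uniqueness of the universal covering provides $F$. From now on we assume that $X$ is an interval or a circle.

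*Step 2: Polar coordinates.* Let $x\in X$ and $\Phi=\pi^{-1}(x)$. Choose $\rho>0$ such that every point within distance $\rho$ of $x$ lies on a shortest segment of length $\rho$ starting at $x$. We claim:

> $(*)$ If $\Phi$ contains a smooth open arc through $p$, and $\nu$ is either unit normal to the arc at $p$, then $d(\exp_p(s\nu),\Phi)=s$ for $0\le s\le\rho$.

Since $\pi$ is open, $\Phi$ has empty interior. Choose points $q_j\notin\Phi$ that converge to $p$ from the side of $\nu$. By the submetry property there are points $z_j$ with
$$d(z_j,\Phi)=\rho=d(q_j,\Phi)+d(q_j,z_j).$$
Shortest geodesics from $q_j$ to $z_j$ miss $\Phi$. A subsequence converges to a geodesic of length $\rho$ that starts at $p$ and realizes the distance to $\Phi$. This geodesic is normal to the arc. Its initial vector is $\nu$, since otherwise the approximating geodesics would cross the arc. This proves $(*)$.

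Let $\Sigma$ be a component of a regular level set of $\varphi$. Parametrize it periodically by arc length $\theta\in\mathbb R$, and let $\ell$ be its length. The map $\pi$ is constant on $\Sigma$. Otherwise $\pi(\Sigma)$ would contain an open interval, and the level set would have interior points.

Let $\nu$ be the unit normal in the direction of $\nabla\varphi$, and put $\mathcal E(r,\theta)=\exp(r\nu(\theta))$. The pulled-back metric is
$$dr^2+J(r,\theta)^2d\theta^2,$$
where $J(\cdot,\theta)$ solves the scalar Jacobi equation and $J(0,\theta)=1$. Let $(a,b)$ be the largest interval about $0$ on which $J>0$ for all $\theta$.

The set of $r\in(a,b)$ for which $\pi\circ\mathcal E(r,\cdot)$ is constant is closed and contains $0$. It is open by $(*)$, because distance spheres in $X$ are finite. Hence $\pi\circ\mathcal E(r,\theta)=\beta(r)$ on $(a,b)$ for a path $\beta$. By $(*)$,
$$\delta(\beta(r+s),\beta(r))=|s|\qquad\text{for each $r$ and all small $s$.} \tag{4}$$

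Suppose that $b<\infty$. By continuity, $\mathcal E(b,\cdot)$ takes its values in one fiber. If $J(b,\theta)\ne0$, then $(*)$ shows that $J(\cdot,\theta)$ has no zero in $(b-\rho,b+\rho)$, since a normal geodesic stops minimizing beyond a focal point. On the other hand, zeros of $J(\cdot,\theta)$ are simple, so they persist when $\theta$ varies. The nonempty closed set $\{\theta:J(b,\theta)=0\}$ is therefore also open.

Consequently $\mathcal E(b,\cdot)$ is a single point. The map $\theta\mapsto\partial_r\mathcal E(b,\theta)$, from $\Sigma$ to the unit circle at that point, has speed $|\partial_rJ(b,\theta)|>0$. It is injective, as one sees by following the geodesics back to $\Sigma$. So it is a diffeomorphism, and
$$\int_0^\ell|\partial_rJ(b,\theta)|\,d\theta=2\pi . \tag{5}$$
The same argument applies if $a>-\infty$.

Add one point to $(a,b)\times\Sigma$ at each finite end. The result is a complete smooth surface on which $\mathcal E$ is a local isometry to $M$. Since $M$ is simply connected, $\mathcal E$ is an isometry. Since $M$ is compact, both ends are finite. Thus $(r,\theta)$ are global polar coordinates on $M$.

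The same holds on $M'$, starting from any component $\Sigma'$ of a regular level set of $\varphi'$. We denote the resulting data by $\mathcal E',J',\beta',a',b',\ell'$.

*Step 3: The wave front relation.* Let $\mathcal K$ be the Schwartz kernel of $U$, and put
$$\mathcal R=\{(p',\xi';p,\xi):(p',\xi';p,-\xi)\in\operatorname{WF}(\mathcal K)\}.$$
This set is closed and conic. By Step 1, $\pi(p)=\pi'(p')$ on the support of $\mathcal K$, hence on $\mathcal R$.

The operators $U$ and $U^{-1}$ preserve smoothness, since they intertwine all powers of the Laplacians. Suppose that $UP=P'U$, where $P$ and $P'$ are differential operators of the same order with real principal symbols $\sigma$ and $\sigma'$. Then $\mathcal K$ is annihilated by $P'\otimes1-1\otimes P^{t}$. By (H),
$$\sigma=\sigma'\text{ on }\mathcal R,\text{ and $\mathcal R$ is invariant under the simultaneous flows of $\sigma$ and $\sigma'$.} \tag{6}$$
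In particular, $|\xi|=|\xi'|\neq0$ on $\mathcal R$, and $\mathcal R$ is invariant under the geodesic flows.

Every nonzero covector $(p,\xi)$ occurs in $\mathcal R$. Otherwise, take $u\in L^2(M)$ whose wave front set is the ray through $(p,\xi)$. By the rule for wave front sets under integral operators [Hö, Theorem 8.2.13], $Uu$ would be smooth, and then so would $u$.

Choose a common regular value $t_0$ in the common range of $\varphi$ and $\varphi'$. The signed distances to the two level sets are the pullbacks of one continuous function on $X$, namely
$$\operatorname{sgn}(\hat\varphi-t_0)\,\delta(\cdot,\hat\varphi^{-1}(t_0)).$$
Compose them with a smooth function of small support that equals the identity near $0$. We obtain smooth functions $h,h'$ with $UhU^{-1}=h'$. Then $U$ also intertwines $D=\frac i2[\Delta,h]$ and $\Delta-D^2$ with their primed counterparts. Near any component of either level set, in the coordinates of Step 2, the principal symbols of $h$, $D$ and $\Delta-D^2$ are
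$$r,\qquad \xi_r,\qquad \xi_\theta^2/J^2 . \tag{7}$$

Choose a point of $\mathcal R$ with $\varphi(p)=t_0$, $\xi_r=0$ and $|\xi|=1$. By (6), the same equations hold for $(p',\xi')$. Let $\Sigma$ and $\Sigma'$ be the components through $p$ and $p'$. Choose their parametrizations so that both covectors equal $d\theta$ at $\theta=0$.

At $r=0$ we have $J=1$ for all $\theta$. So the flow of the third symbol in (7) keeps $r=0$ and $\xi_\theta=1$, and moves $\theta$ with speed $2$, on both surfaces. The two values of $\xi_r$ remain equal by (6). The flow of the first symbol then changes them by any common amount. Since $\mathcal R$ is conic, we conclude that, for every $\theta\in\mathbb R$ and $0<\varepsilon<1$, it contains the pair of covectors at $(0,\theta)$ with
$$(\xi_r,\xi_\theta)=(\sqrt{1-\varepsilon^2},\ \varepsilon).$$

*Step 4: Comparison of the metrics.* Follow the two unit speed geodesics with these initial covectors, and let $r(s)$ and $r'(s)$ be their radial coordinates. Let $s$ range over a compact subinterval of $(a,b)\cap(a',b')$, and let $\varepsilon$ be small. The pair of geodesics stays in $\mathcal R$, so
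$$\beta(r(s))=\beta'(r'(s)).$$
By (4), this gives $|\dot r(s)|=|\dot r'(s)|$.

Hamilton's equations give $\dot\xi_\theta=\xi_\theta^2J^{-3}\partial_\theta J$, hence $\xi_\theta(s)=\varepsilon+O(\varepsilon^2)$. As $\varepsilon\to0$, the geodesic on $M$ converges to $s\mapsto\mathcal E(s,\theta)$. Since $1-\dot r^2=\xi_\theta^2/J^2$, we obtain
$$\lim_{\varepsilon\to0}\frac{1-\dot r(s)^2}{\varepsilon^2}=\frac1{J(s,\theta)^2},$$
and likewise on $M'$.

Thus $J=J'$ and $\beta=\beta'$ on $(a,b)\cap(a',b')$, for all $\theta\in\mathbb R$. The endpoints are the first zeros of $J$ and $J'$ on either side of $0$, so $a=a'$ and $b=b'$. Now (5) gives $\ell=\ell'$. Therefore $F=\mathcal E'\circ\mathcal E^{-1}$ is an isometry with $\pi'\circ F=\pi$. ∎
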